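\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\O{\Omega}
\def\p{\partial}
\def\n{\nabla}
\def\W{\mathcal W}
\def\E{\mathcal E}
\def\e{\varepsilon}
\def\Cap{{\rm Cap}}
\def\div{{\rm div}\,}
\def\tr{{\rm tr}}

\begin{document}
\title[Brunn--Minkowski inequality without convexity]{Brunn--Minkowski inequality for anisotropic $p$-capacity without convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Brunn--Minkowski inequality for the anisotropic $p$-capacity, $1\le p<n$, for arbitrary compact sets in $\R^n$, and determine the equality case for smooth sets when $p>1$. To our knowledge this is new already for the Newtonian capacity. As consequences, we obtain Alexandrov--Fenchel type inequalities for non-convex domains, weighted by an arbitrary convex body. We also prove that the total positive anisotropic mean curvature of any domain is at least that of every convex body it contains.
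\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a Minkowski norm on $\R^n$, $n\ge3$, with closed unit Wulff ball $\W$. For a smooth convex domain $\O$, the anisotropic Minkowski inequality reads
\begin{equation}\label{mink}
\int_{\p\O}H_FF(\nu)\,d\sigma\ge(n-1)\,|\p\O|_F^{\frac{n-2}{n-1}}\,|\p\W|_F^{\frac1{n-1}}.
\end{equation}
Much work has gone into removing convexity. In the Euclidean case, \eqref{mink} was proved for star-shaped mean convex domains by Guan--Li \cite{GL}, and for outward minimising domains by Huisken (see \cite{FS}). Agostiniani--Fogagnolo--Mazzieri \cite{AFM} derived the latter result from monotonicity formulas for $p$-capacitary potentials, and Xia--Yin \cite{XY} did so for every $F$. Very recently the Euclidean inequality was established for all mean convex surfaces in $\R^3$ \cite{LL,A1,A2}.

For convex bodies, \eqref{mink} is one first variation of a Brunn--Minkowski inequality. Such an inequality holds for the anisotropic $p$-capacity
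$$\Cap_p(A)=\inf\Big\{\int_{\R^n}F^p(\n v)\,dx:\ v\in C_c^\infty(\R^n),\ v\ge1\hbox{ on }A\Big\}$$
of convex sets. It is due to Borell \cite{Bo} for the Newtonian capacity, with the equality case by Caffarelli--Jerison--Lieb \cite{CJL}, to Colesanti--Salani \cite{CS} for $1<p<n$, and to Akman--Gong--Hineman--Lewis--Vogel \cite{AGHLV} for general $F$. For the volume, the first Dirichlet eigenvalue and the torsional rigidity, convexity is known to be unnecessary, see \cite{Col}. For capacities, all the results that we know of assume it.

In this paper we remove that assumption. By a {\it smooth set} we mean the closure of a nonempty bounded open set with smooth boundary. We write $\hat A$ for the union of $A$ with the bounded components of $\R^n\setminus A$.

\begin{theorem}\label{thm:BM}
Let $1\le p<n$. For all nonempty compact sets $A,B\subset\R^n$,
\begin{equation}\label{BM}
\Cap_p(A+B)^{\frac1{n-p}}\ge\Cap_p(A)^{\frac1{n-p}}+\Cap_p(B)^{\frac1{n-p}}.\end{equation}
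If $p>1$ and $A,B$ are smooth sets, then equality holds if and only if $\hat A$ and $\hat B$ are homothetic convex bodies.
\end{theorem}

Differentiating \eqref{BM}, we get one inequality for each convex body $L$. Here $h_L$ is the support function of $L$, and $H_F^+=\max(H_F,0)$.

\begin{theorem}\label{thm:mixed}
Let $\bar\O$ be a smooth set and let $L$ be a compact convex set containing the origin. Then
\begin{equation}\label{mixed1}
\int_{\p\O}H_F^+\,h_L(\nu)\,d\sigma\ge(n-1)\,\Cap_1(\bar\O)^{\frac{n-2}{n-1}}\,\Cap_1(L)^{\frac1{n-1}}.
\end{equation}
If $1<p<n$ and $u$ is the anisotropic $p$-capacitary potential of $\bar\O$, then
\begin{equation}\label{mixedp}
\int_{\p\O}F^p(\n u)\,h_L(\nu)\,d\sigma\ge\frac{n-p}{p-1}\,\Cap_p(\bar\O)^{1-\frac1{n-p}}\,\Cap_p(L)^{\frac1{n-p}}.
\end{equation}
\end{theorem}

For $L=\W$, \eqref{mixed1} gives the extended Minkowski inequality of \cite{AFM,XY}, and \eqref{mixedp} is the ``second effective inequality'' used in \cite{XY} to prove its $L^p$ version. For general $L$ we obtain an Alexandrov--Fenchel inequality for mixed volumes, whose definition for non-convex $\O$ is recalled in \eqref{mv}.

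\begin{corollary}\label{cor:AF}
If $\O$ is a bounded outward $F$-minimising open set with smooth boundary, then for every compact convex set $L$,
$$V(\O[n-2],L,\W)^{n-1}\ge V(\O[n-1],\W)^{n-2}\,V(L[n-1],\W).$$
\end{corollary}

The other basic property of mixed volumes is their monotonicity under inclusion. We show that it also survives, with no condition on the outer set.

\begin{theorem}\label{thm:incr}
Let $Z$ be compact and let $K\subset Z$ and $L$ be nonempty compact convex sets. Then
$$\Cap_1(Z+L)-\Cap_1(Z)\ge\Cap_1(K+L)-\Cap_1(K).$$
\end{theorem}

\begin{theorem}\label{thm:mono}
Let $\bar\O$ be a smooth set, and let $K\subset\bar\O$ and $L\ni0$ be nonempty compact convex sets. Then
\begin{equation}\label{mono}
\int_{\p\O}H_F^+\,h_L(\nu)\,d\sigma\ge n(n-1)\,V(K[n-2],L,\W).
\end{equation}
For $L=\W$, equality holds if and only if $\bar\O=K$.
\end{theorem}

In particular $\int_{\p\O}H^+\ge\int_{\p K}H$ whenever $K\subset\bar\O$ is smooth and convex. In Euclidean $\R^3$ the right hand side is a multiple of the mean width, and estimates of this type are due to Topping \cite{Top1,Top2}. In higher dimensions \eqref{mono} does not follow from \eqref{mixed1}, since it is sharp for every smooth convex body.

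The proof of Theorem \ref{thm:BM} rests on the Minkowski addition of level sets, which goes back to \cite{Bo,CS}. The second order computation in Section \ref{sect:3} is of the kind used by Longinetti--Salani \cite{LS} and Bianchini--Longinetti--Salani \cite{BLS} for quasiconcave functions and envelopes. We observe that it needs no convexity of either summand. The remaining difficulty is that the potentials may have critical points, and are not even known to be nonconstant on open sets. We handle this with a translation argument in the spirit of Barles--Busca \cite{BB}. Theorem \ref{thm:incr} is proved differently, by raising a concave barrier through an obstacle problem and comparing contact sets.

\begin{remark}
We do not prove \eqref{mink} for all mean convex domains. In the Euclidean case with $n\ge4$ this remains open, as far as we know. The quantity $\Cap_1(\bar\O)$ in \eqref{mixed1} is the area of the outward minimising hull, which can be smaller than $|\p\O|_F$.
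\end{remark}

The paper is organized as follows. Section \ref{sect:2} collects the known facts that we use. In Section \ref{sect:3} we prove an inclusion for sums of level sets, and in Section \ref{sect:4} we deduce Theorem \ref{thm:BM}. Section \ref{sect:5} contains the proofs of Theorem \ref{thm:mixed} and Corollary \ref{cor:AF}, and Section \ref{sect:6} those of Theorems \ref{thm:incr} and \ref{thm:mono}.

\section{Preliminaries}\label{sect:2}

\subsection{Minkowski norm, anisotropic curvature, mixed volumes}\

As in \cite{XY}, $F$ is a norm, smooth on $\R^n\setminus\{0\}$, with $\n^2(F^2)>0$ there. Its dual norm is $F^o$, and $\W=\{F^o\le1\}$, so that $h_\W=F$. For a smooth set $\bar\O$ with outward unit normal $\nu$, let $|\p\O|_F=\int_{\p\O}F(\nu)d\sigma$. The anisotropic principal curvatures $\kappa_F$ are the eigenvalues of the differential of $\n F(\nu)$, and $H_F$ is their sum. For a regular sublevel set of a function $\psi$, they are the eigenvalues of $\n^2F(\n\psi)\n^2\psi$ with one zero removed, and $H_F=\div(\n F(\n\psi))$.

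We write $V$ for the mixed volume \cite{Sch}, with $K[j]$ standing for $j$ copies of $K$. For smooth convex $\bar\O$,
\begin{equation}\label{mv}
\begin{aligned}
V(\O[n-1],\W)&=\frac1n|\p\O|_F,\\
V(\O[n-2],L,\W)&=\frac1{n(n-1)}\int_{\p\O}H_Fh_L(\nu)\,d\sigma.
\end{aligned}
\end{equation}
For non-convex $\O$ we take \eqref{mv} as the definition. We call $L$ {\it regular} if it is a convex body with smooth, positively curved boundary. Every compact convex set is a decreasing limit of regular bodies that contain it in their interior.

\subsection{Anisotropic $p$-capacity}\

The capacity is monotone, translation invariant and homogeneous of degree $n-p$, and Lipschitz test functions may be used in its definition. It is {\it outer continuous}: if $A_j\supset A$ are compact and converge to $A$ in the Hausdorff distance, then $\Cap_p(A_j)\to\Cap_p(A)$. By Sard's theorem, every nonempty compact set is such a limit of smooth sets containing it in their interior.

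Moreover, $\Cap_1(A)$ is the infimum of $|\p U|_F$ over smooth bounded open sets $U\supset A$, see \cite[Section 2.2]{Maz}. In particular
\begin{equation}\label{capconvex}
\Cap_1(K)=nV(K[n-1],\W)\quad\hbox{for compact convex }K.
\end{equation}
For smooth sets, \cite[Proposition 6.3]{XY} gives
\begin{equation}\label{pto1}
\lim_{p\to1^+}\Cap_p(A)=\Cap_1(A).
\end{equation}

\subsection{Anisotropic $p$-capacitary potential}\

Let $1<p<n$ and $a_{ij}(\xi)=\p_{\xi_i}\p_{\xi_j}(F^p/p)$. This matrix is positive definite and homogeneous of degree $p-2$. A smooth set $A$ has a {\it potential} $u_A$, the unique minimiser of the capacity problem. We put $A_t=\{u_A\ge t\}$ and use the following standard facts, see \cite[Section 3]{XY} and \cite{HKM}.

\begin{enumerate}
\item[(P1)] $u_A$ is continuous, equals $1$ on $\hat A$, and tends to $0$ at infinity. On $\R^n\setminus\hat A$ it satisfies $0<u_A<1$, is of class $C^{1,\alpha}_{loc}$, and is a weak solution of $\div(F^{p-1}\n F(\n u))=0$. Where $\n u_A\neq0$ it is smooth and $a_{ij}(\n u_A)\p_{ij}u_A=0$. It is smooth up to $\p\hat A$, with nonzero gradient there.
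\item[(P2)] Weak solutions obey the comparison principle, and a solution with a local extremum at a point is constant near that point. The function $u_A$ is a supersolution on all of $\R^n$, so it obeys the strong minimum principle.
\item[(P3)] There is $c=c(n,p,F)>0$ such that, with $\gamma=\frac{n-p}{p-1}$ and as $R\to\infty$,
$$R^\gamma u_A(Rx)\to c\,\Cap_p(A)^{\frac1{p-1}}F^o(x)^{-\gamma}\quad\hbox{in }C^1_{loc}(\R^n\setminus\{0\}).$$
\item[(P4)] $\Cap_p(A_t)=t^{1-p}\Cap_p(A)$ for $0<t\le1$.
\end{enumerate}

\section{Minkowski addition of capacitary potentials}\label{sect:3}

\begin{proposition}\label{prop:incl}
Let $1<p<n$, and let $A,B,C$ be smooth sets with $A+B\subset{\rm int}\,C$. Then
$$A_t+B_t\subset C_t\qquad\hbox{for all }0<t\le1.$$
\end{proposition}

\begin{proof}
Put $u=u_C$ and
$$w(z)=\max_{x+y=z}\min\{u_A(x),u_B(y)\}.$$
The function $w$ is uniformly continuous, satisfies $0<w\le1$, and tends to $0$ at infinity. We have to show that $w\le u$. Fix $0<\delta<1$ and let $g(t)=t+\delta t(1-t)$, so that $g'>0$ and $g''<0$ on $[0,1]$. It suffices to prove $w\le g(u)$, and then let $\delta\to0$.

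Suppose this fails, and define
$$m(h)=\sup_z\big[w(z+h)-g(u(z))\big].$$
Then $m(0)>0$. Choose $r>0$ such that $m(h)\ge m(0)/2$ and $A+B-h\subset C$ for $|h|<r$. For these $h$ the set $M_h$ of maximum points is nonempty and compact. On $M_h$ we have $g(u)\le1-m(0)/2$ and $w(\cdot+h)\ge m(0)/2$. Hence all the $M_h$ lie in one compact subset of $\R^n\setminus\hat C$. In particular,
\begin{equation}\label{notin}
z+h\notin A+B\qquad\hbox{for }z\in M_h.
\end{equation}

\noindent{\bf Step 1.} {\it $\n u=0$ on $M_h$.}

Assume that $z\in M_h$ and $\n u(z)\ne0$. Put $\varphi=g(u)+m(h)$ and $\xi=\n\varphi(z)\ne0$. Let $z+h=x+y$ realise the value $t=w(z+h)$. For all $k,l\in\R^n$,
\begin{equation}\label{touch}
\varphi(z+k+l)\ge\min\{u_A(x+k),u_B(y+l)\},
\end{equation}
with equality at $k=l=0$.

If $u_A\ge t$ near $x$, then \eqref{touch} with $l=0$ shows that $\varphi$ has a local minimum at $z$, contrary to $\xi\neq0$. The same applies to $u_B$ near $y$. Hence $u_A(x)=u_B(y)=t$, and neither $x\in{\rm int}\,\hat A$ nor $y\in{\rm int}\,\hat B$. If $t=1$, then $x\in\p\hat A\subset A$ and $y\in\p\hat B\subset B$, contrary to \eqref{notin}. So $t<1$, and $u_A$, $u_B$ are $C^1$ near $x$, $y$.

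By \eqref{touch}, the two linear forms
$$\langle\n u_A(x),k\rangle-\langle\xi,k+l\rangle,\qquad\langle\n u_B(y),l\rangle-\langle\xi,k+l\rangle$$
in $(k,l)$ are never both positive. Therefore some convex combination of them, with weights $a$ and $b=1-a$, vanishes identically. This means
\begin{equation}\label{grad}
a\n u_A(x)=\xi=b\n u_B(y).
\end{equation}
Thus $a,b>0$, both gradients are nonzero, and $u_A,u_B$ are smooth near $x,y$.

Consider the equation
$$u_A(x+ak+\tau\xi)=u_B(y+bk-\tau\xi).$$
By \eqref{grad}, at $(k,\tau)=0$ the difference of the two sides has zero derivative in $k$ and positive derivative in $\tau$. So the equation has a solution $\tau=\tau(k)=O(|k|^2)$. The minimum of two equal numbers equals their average with weights $a,b$. Hence \eqref{touch} gives
\begin{align*}
\varphi(z+k)&\ge a\,u_A(x+ak+\tau\xi)+b\,u_B(y+bk-\tau\xi)\\
&=t+\langle\xi,k\rangle+\tfrac12\big(a^3\n^2u_A(x)+b^3\n^2u_B(y)\big)(k,k)+o(|k|^2),
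\end{align*}
where the terms linear in $\tau$ cancel by \eqref{grad}. It follows that
$$\n^2\varphi(z)\ge a^3\n^2u_A(x)+b^3\n^2u_B(y).$$
The vectors $\n u_A(x)$, $\n u_B(y)$ and $\n u(z)$ are positive multiples of $\xi$. By (P1) and the homogeneity of $a_{ij}$, we obtain
$$0\le a_{ij}(\xi)\varphi_{ij}(z)=g''(u)\,a_{ij}(\xi)u_iu_j<0,$$
which is absurd.

\smallskip
\noindent{\bf Step 2.} {\it $m$ is constant on $\{|h|<r\}$.}

Let $h,h'$ be nearby points of this ball and let $z\in M_h$. By Step 1 and $C^{1,\alpha}$ regularity,
$$m(h')\ge w(z+h)-g(u(z+h-h'))\ge m(h)-C_0|h-h'|^{1+\alpha},$$
with $C_0$ independent of $h,h'$. Exchanging $h$ and $h'$, we see that $m$ is differentiable with zero derivative.

\smallskip
\noindent{\bf Step 3.} {\it $M_0$ is open.}

Let $z\in M_0$. For $|h|<r$, Step 2 gives
$$w(z+h)-g(u(z))\le m(0),\qquad w(z)-g(u(z-h))\le m(0).$$
So $w$ has a local maximum at $z$, and $u$ has a local minimum at $z$. By (P2), $u$ is constant near $z$.

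Let $z=x+y$ realise $t=w(z)$. We claim that $u_A\equiv t$ near $x$ or $u_B\equiv t$ near $y$. If $t=1$, then \eqref{notin} forces $x\in{\rm int}\,\hat A$ or $y\in{\rm int}\,\hat B$, and the claim holds. Let $t<1$. If $u_A>t$ at points arbitrarily close to $x$, and $u_B>t$ at points arbitrarily close to $y$, then $w>t$ at points arbitrarily close to $z$, which is false. So one of the two functions has a local maximum with value $t<1$, and the claim follows from (P2).

The claim gives $w\ge t$ near $z$. Hence $w$ is also constant near $z$, and a neighbourhood of $z$ lies in $M_0$.

Thus $M_0$ is a nonempty, compact and open subset of $\R^n$. This contradiction completes the proof.
\end{proof}

\section{Brunn--Minkowski inequality}\label{sect:4}

\subsection{The inequality}\

Let $p>1$ and let $A,B,C$ be as in Proposition \ref{prop:incl}. Put $\rho(t)=(c/t)^{1/\gamma}$ and fix $0<\e<1$. By (P3), for small $t$,
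$$(1-\e)\rho(t)\,\Cap_p(A)^{\frac1{n-p}}\W\subset A_t\subset(1+\e)\rho(t)\,\Cap_p(A)^{\frac1{n-p}}\W,$$
and likewise for $B$ and $C$. Since $\e$ is arbitrary, Proposition \ref{prop:incl} gives
$$\Cap_p(A)^{\frac1{n-p}}+\Cap_p(B)^{\frac1{n-p}}\le\Cap_p(C)^{\frac1{n-p}}.$$
By \eqref{pto1} this also holds for $p=1$. Letting $C$ shrink to $A+B$ proves \eqref{BM} for smooth sets. The general case follows by approximating $A$ and $B$ from outside and using outer continuity.

\subsection{The equality case}\

Let $p>1$ and let $A,B$ be smooth sets. If $\hat A$ and $\hat B$ are homothetic convex bodies, then equality holds, because $\Cap_p(A)=\Cap_p(\hat A)$, $\Cap_p(B)=\Cap_p(\hat B)$ and $A+B\subset\hat A+\hat B$.

For the converse we use the convex case \cite[Theorem A]{AGHLV}: if $1<p<n$ and two convex bodies give equality in \eqref{BM}, then they are homothetic.

Assume equality for $A,B$. Proposition \ref{prop:incl}, (P4) and outer continuity give
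\begin{equation}\label{levelmono}
\Cap_p(A_t+B_t)\le t^{1-p}\Cap_p(A+B),\qquad0<t\le1.
\end{equation}
By (P4) and \eqref{BM}, every pair $A_t,B_t$ therefore gives equality in \eqref{BM}.

The limit in (P3) has nonvanishing gradient, so by the Schauder estimates the convergence there holds in $C^2_{loc}$. Hence $A_{t_0}$ and $B_{t_0}$ are convex for some small $t_0$, and so they are homothetic. After translating $B$, we have $B_{t_0}=\mu A_{t_0}$ with $\mu>0$. Put $u=u_A$ and $v(x)=u_B(\mu x)$, and let
$$I=\{t\in[t_0,1]:\ A_t\hbox{ is convex and }\{v\ge t\}=A_t\}.$$
This set contains $t_0$ and is closed under increasing limits, so it has a maximum $t^*$. We must show that $t^*=1$.

Suppose $t^*<1$. By the comparison principle, $u=v$ outside $A_{t^*}$. Each point of $\p A_{t^*}$ is touched by a Wulff ball from outside. Comparison with $\alpha+\beta F^o(x-x_0)^{-\gamma}$ on an annulus inside that ball gives $\n u\ne0$ at the point.

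So on a thin connected neighbourhood $N$ of $\p A_{t^*}$, both $u$ and $v$ are smooth, and $u-v$ solves a linear elliptic equation with smooth coefficients. It vanishes on an open subset of $N$. By Aronszajn's unique continuation theorem \cite{Ar}, $u=v$ on $N$.

By the strong minimum principle, $u,v>t^*$ in the interior of $A_{t^*}$. Thus for $t>t^*$ close to $t^*$, we have $\{v\ge t\}=A_t$, and $A_t$ is a smooth set with connected complement. Equality for the pair $A_t$, $B_t=\mu A_t$ says that
$$\Cap_p(A_t+\mu A_t)=\Cap_p((1+\mu)A_t).$$
The set $A_t+\mu A_t$ contains $(1+\mu)A_t$ and is the closure of its interior. If it were larger, it would contain a ball on which the potential of $(1+\mu)A_t$ is less than $1$. Its capacity would then be strictly larger, by uniqueness of the minimiser. So $A_t+\mu A_t=(1+\mu)A_t$, and a closed set with this property is convex. Hence $t\in I$, a contradiction.

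Therefore $\hat A=A_1$ is convex and $\hat B=\mu\hat A$. This proves Theorem \ref{thm:BM}. \qed

\begin{remark}
Inequality \eqref{levelmono} plays the role of the monotonicity formulas in \cite{AFM,XY}. It holds at every level, regardless of critical points. Note also that \eqref{BM} extends to all norms, including crystalline ones, by uniform approximation of $F$ on the unit sphere.
\end{remark}

\section{Mixed anisotropic Minkowski inequalities}\label{sect:5}

Let $\bar\O$ be a smooth set, and let $L$ be regular with $0\in{\rm int}\,L$. For small $s\ge0$, the boundary of $\O_s=\bar\O+sL$ is parametrised by $x+s\n h_L(\nu(x))$, $x\in\p\O$. These hypersurfaces foliate an outer collar of $\p\O$, with normal speed $h_L(\nu)>0$.

\begin{lemma}\label{lem:var}
As $s\to0^+$,
\begin{align}
\Cap_1(\O_s)&\le\Cap_1(\bar\O)+s\int_{\p\O}H_F^+h_L(\nu)\,d\sigma+o(s),\label{var1}\\
\Cap_p(\O_s)&\le\Cap_p(\bar\O)+s(p-1)\int_{\p\O}F^p(\n u)h_L(\nu)\,d\sigma+o(s),\quad p>1.\label{varp}
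\end{align}
\end{lemma}

\begin{proof}
On the collar let $Y=\n F(\nu)$, where $\nu$ is the normal of the leaves. Then $F^o(Y)=1$, and $\div Y$ is the anisotropic mean curvature of the leaves. Let $v$ be a Lipschitz test function with $0\le v\le1$ and $v=1$ on $\bar\O$. Let $\zeta$ equal $1$ on $\O_s$, vanish outside $\O_{s+\delta}$, and depend linearly on the leaf parameter in between.

Then $F(\n\zeta)=-\langle Y,\n\zeta\rangle$ and $F(\n v)\ge-\langle Y,\n v\rangle$. So $w=\max(v,\zeta)$ satisfies
$$\int F(\n w)-\int F(\n v)\le-\int\langle Y,\n(w-v)\rangle\le\int_{\O_{s+\delta}\setminus\bar\O}(\div Y)^+dx.$$
Taking the infimum over $v$ and letting $\delta\to0$ gives \eqref{var1}.

For \eqref{varp}, we may fill in the cavities of $\bar\O$, on which $\n u=0$. Let $X$ be a smooth vector field equal to $\n h_L(\nu)$ on $\p\O$, and supported so close to $\p\O$ that $u$ is smooth on the exterior part of its support. We use $u\circ({\rm id}+sX)^{-1}$ as a competitor for $\O_s$. The derivative of its energy at $s=0$ is
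$$\int_{\R^n\setminus\bar\O}\big(F^p\delta_{ij}-pF^{p-1}F_iu_j\big)\p_iX^j\,dx=(p-1)\int_{\p\O}F^p(\n u)\langle X,\nu\rangle\,d\sigma,$$
since the tensor in brackets is divergence free by the equation for $u$.
\end{proof}

\noindent{\it Proof of Theorem \ref{thm:mixed}.} By approximation we may take $L$ as above. By \eqref{BM},
$$\Cap_p(\O_s)\ge\Big(\Cap_p(\bar\O)^{\frac1{n-p}}+s\,\Cap_p(L)^{\frac1{n-p}}\Big)^{n-p}.$$
We compare the terms of order $s$ with Lemma \ref{lem:var}. \qed

\medskip
\noindent{\it Proof of Corollary \ref{cor:AF}.} An outward $F$-minimising set has $H_F\ge0$ and $\Cap_1(\bar\O)=|\p\O|_F$, see \cite[Section 6]{XY}. Since $\int_{\p\O}H_F\nu\,d\sigma=0$, we may translate $L$ so that it contains the origin. The assertion follows from \eqref{mixed1}, \eqref{mv} and \eqref{capconvex}. \qed

\section{Monotonicity of the anisotropic total mean curvature}\label{sect:6}

\subsection{A regularised obstacle problem}\

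For $0<\e<1$ let
$$G(\xi)=\sqrt{\e^8+F(\xi)^2}-\e^4+\e|\xi|^2.$$
This function is even, uniformly convex and $C^{1,1}$. It converges smoothly to $F$ away from the origin as $\e\to0$, and
\begin{equation}\label{Gbound}
\max\{F-\e^4,\ \e|\xi|^2\}\le G\le F+\e|\xi|^2.
\end{equation}
An {\it obstacle} is a locally Lipschitz function $\phi$ with $\{\phi\ge0\}$ compact. Define
$$\E(\phi)=\min\Big\{\int_{\R^n}G(\n u)\,dx:\ u\in\dot W^{1,2}(\R^n),\ u\ge\phi\Big\},$$
and let $u[\phi]$ be the unique minimiser. It is nonnegative and depends only on $\phi^+$.

If $\phi_1^+\le\phi_2^++c$ with a constant $c\ge0$, then $u[\phi_1]\le u[\phi_2]+c$. To see this, use the competitors $\min(u_1,u_2+c)$ and $\max(u_2,u_1-c)$, whose energies have the same sum as those of $u_i=u[\phi_i]$. Applying this to translates shows that $u[\phi]$ is Lipschitz, and hence tends to $0$ at infinity. Finally, $-\div\n G(\n u)$ is a nonnegative measure supported on $\{u=\phi\}$.

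\begin{lemma}\label{lem:lim}
$\displaystyle\lim_{\e\to0}\E(\phi)=\int_0^\infty\Cap_1(\{\phi\ge t\})\,dt.$
\end{lemma}

\begin{proof}
Fix $\delta>0$. Take nonnegative, almost optimal test functions $v_j$ for the finitely many nonempty sets $\{\phi\ge j\delta\}$, $j\ge0$. Then $\delta\sum v_j\ge\phi$. With \eqref{Gbound}, this gives the upper bound up to an error $O(\delta)$.

For the lower bound let $u=u[\phi]$. By \eqref{Gbound}, $\int|\n u|^2\le C/\e$. The Sobolev inequality then gives $|\{u>\delta\}|\le C_\delta\e^{-n/(n-2)}\le C_\delta\e^{-3}$. The function $\min\{(u-j\delta)^+,\delta\}/\delta$ is a test function for $\{\phi\ge(j+1)\delta\}$. Summing over $j\ge1$, we get
$$\E(\phi)+C_\delta\e\ge\int_{\{u>\delta\}}F(\n u)\,dx\ge\int_{2\delta}^\infty\Cap_1(\{\phi\ge t\})\,dt.$$
We let $\e\to0$ and then $\delta\to0$.
\end{proof}

Next let $\psi\in C^{1,1}_{loc}(\R^n)$ be convex with $\psi\to\infty$ at infinity, and let $\lambda=\div\n G(\n\psi)\ge0$. For an obstacle $\phi$ put
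$$b_s=s-\psi,\quad u_s=u[\max(\phi,b_s)],\quad e(s)=\E(\max(\phi,b_s)),\quad C_s=\{u_s=b_s\}.$$

\begin{lemma}\label{lem:der}
The function $e$ is locally Lipschitz, and $e'(s)=\int_{C_s}\lambda\,dx$ for almost every $s$.
\end{lemma}

\begin{proof}
Let $\delta>0$ and $w=\max(u_s,b_{s+\delta})$. Then $0\le w-u_s\le\delta$, and by convexity of $G$,
$$0\le e(s+\delta)-e(s)\le\int\langle\n G(\n w),\n(w-u_s)\rangle=\int(w-u_s)\lambda\,dx.$$
The set $\{w>u_s\}$ decreases to $C_s$ as $\delta\to0$. So $e$ is locally Lipschitz and $e'\le\int_{C_s}\lambda$.

Let $\mu=-\div\n G(\n u_s)$. We have $u_{s+\delta}\ge u_s$ everywhere, and $u_{s+\delta}\ge u_s+\delta$ on $C_s$. By convexity again,
$$e(s+\delta)-e(s)\ge\int(u_{s+\delta}-u_s)\,d\mu\ge\delta\,\mu(C_s).$$
It remains to show that $\mu(C_s)\ge\int_{C_s}\lambda$ for almost every $s$.

We work in the open set $O=\{b_s>\phi\}$ and use the Lewy--Stampacchia argument, see \cite{KS}. For $0\le\zeta\in C_c^\infty(O)$ let $\zeta_\delta=\zeta\,(1-(u_s-b_s)/\delta)^+$. Since $\zeta_\delta=\zeta$ on the support of $\mu$ and $\n G$ is monotone,
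$$\int\zeta\,d\mu\le\int\zeta_\delta\lambda\,dx+\int_{\{u_s-b_s<\delta\}}|\n G(\n u_s)-\n G(\n b_s)|\,|\n\zeta|\,dx.$$
The last term tends to $0$ with $\delta$, because $\n u_s=\n b_s$ almost everywhere on $C_s$. Thus $0\le\mu\le\lambda\,dx$ in $O$, and difference quotients give $u_s\in W^{2,2}_{loc}(O)$.

The Sobolev vector fields $\n G(\n u_s)$ and $\n G(\n b_s)$ agree almost everywhere on $C_s\cap O$, hence so do their divergences. So $\mu(C_s\cap O)=\int_{C_s\cap O}\lambda$. Finally, $C_s\setminus O\subset\{\phi+\psi=s\}$ is a null set for all but countably many $s$.
\end{proof}

\subsection{Comparison of contact sets}\

\begin{proposition}\label{prop:master}
Let $\psi$ be smooth with $\n^2\psi>0$, $\psi\to\infty$ at infinity, and $m=\min\psi<0$. Put $K_t=\{\psi\le t\}$. Let $Z\supset K_0$ be compact and let $L$ be regular. Then
$$\Cap_1(Z+L)-\Cap_1(Z)\ge\Cap_1(K_0+L)-\Cap_1(K_0)+\int_{Z\setminus K_0}\mathcal S\,dx.$$
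Here, with $S=\n^2\psi$, $P=\n^2F(\n\psi)$ and $Q=\n^2h_L(\n\psi)$,
$$\mathcal S=\tr(PS)\tr(QS)-\tr(PSQS)\ge0.$$
\end{proposition}

\begin{proof}
\noindent{\bf Step 1.} {\it Adding $L$ to the barrier.}

Let $\psi^L(y)=\min_{z\in L}\psi(y-z)$. Its sublevel sets are $K_t+L$. It is convex and locally semiconcave, hence $C^{1,1}_{loc}$. Let $x_0$ be the minimum point of $\psi$. The map
$$\Phi(x)=x+\n h_L(\n\psi(x))$$
is a diffeomorphism of $\R^n\setminus\{x_0\}$ onto $\R^n\setminus(x_0+L)$, and
$$\psi^L\circ\Phi=\psi,\qquad\n\psi^L\circ\Phi=\n\psi,\qquad\n\Phi=I+QS.$$
Hence $\n^2\psi^L\circ\Phi=(S^{-1}+Q)^{-1}$.

Let $\lambda^L=\div\n G(\n\psi^L)$, which vanishes almost everywhere on $x_0+L$, and put
$$\omega=(\lambda^L\circ\Phi)\det\n\Phi-\lambda.$$
Choose a basis in which $S^{1/2}QS^{1/2}$ is diagonal, with entries $q_j\ge0$. Let $g_i\ge0$ be the diagonal entries of $S^{1/2}\n^2G(\n\psi)S^{1/2}$. Then
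\begin{equation}\label{omega}
\omega=\sum_ig_i\Big(\prod_{j\ne i}(1+q_j)-1\Big)\ge\sum_{i\ne j}g_iq_j\ge0,
\end{equation}
and the last sum tends to $\mathcal S$ as $\e\to0$.

By the divergence theorem, $\int_{K_s}\omega$ is the flux of $\n G(\n\psi^L)$ through $\p(K_s+L)$ minus the flux of $\n G(\n\psi)$ through $\p K_s$. Therefore, for $s>m$,
\begin{equation}\label{flux}
\int_{K_s}\omega\,dx\to D(s):=\Cap_1(K_s+L)-\Cap_1(K_s)\quad\hbox{as }\e\to0,
\end{equation}
and the convergence is bounded on bounded intervals.

\smallskip
\noindent{\bf Step 2.} {\it The contact set shrinks.}

Fix $\eta>0$ and let
$$\phi=1-{\rm dist}(\cdot,Z)/\eta,\qquad\phi^L=1-{\rm dist}(\cdot,Z+L)/\eta.$$
We denote by $u_s,e,C_s$ the objects of Lemma \ref{lem:der} for $(\phi,\psi)$, and by $u_s^L,e^L,C_s^L$ those for $(\phi^L,\psi^L)$. For each $z\in L$, the second obstacle lies above the translate of the first by $z$. Hence $u_s^L\ge u_s(\cdot-z)$.

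If $\Phi(x)\in C_s^L$, we take $z=\Phi(x)-x\in L$ and obtain
$$u_s(x)\le u_s^L(\Phi(x))=s-\psi^L(\Phi(x))=s-\psi(x).$$
So $x\in C_s$. By Lemma \ref{lem:der} and the change of variables $\Phi$,
$$(e^L)'(s)-e'(s)\le\int_{C_s}\omega\,dx\qquad\hbox{for almost every }s.$$
Since $u_s\ge0$, we have $C_s\subset K_s$. Since $u_s\ge1$ on $Z$, the set $C_s$ does not meet $Z\cap\{\psi>s-1\}$. With \eqref{omega}, this gives
\begin{equation}\label{diffineq}
(e^L)'(s)-e'(s)\le\int_{K_s}\omega\,dx-\int_{Z\cap\{s-1<\psi\le s\}}\omega\,dx.
\end{equation}

\noindent{\bf Step 3.} {\it Integration.}

Let $T\ge1+\max_{\{\phi\ge0\}}\psi$. Then $e(m)=\E(\phi)$ and $e(T)=\E(T-\psi)$, and likewise for $e^L$. Integrating \eqref{diffineq} over $[m,T]$, we get
$$\E(\phi^L)-\E(\phi)\ge\int_Z\omega\,dx+\Big[\E(T-\psi^L)-\E(T-\psi)-\int_m^T\!\!\int_{K_s}\omega\,dx\,ds\Big].$$
Let $\e\to0$. The bracket tends to $0$ by Lemma \ref{lem:lim} and \eqref{flux}. By \eqref{flux}, \eqref{omega} and Fatou's lemma,
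$$\liminf_{\e\to0}\int_Z\omega\,dx\ge D(0)+\int_{Z\setminus K_0}\mathcal S\,dx.$$
By Lemma \ref{lem:lim}, the left hand side tends to
$$\int_0^1\big[\Cap_1(Z^{\eta t}+L)-\Cap_1(Z^{\eta t})\big]\,dt,$$
where $Z^r$ is the closed $r$-neighbourhood of $Z$. Letting $\eta\to0$ and using outer continuity completes the proof.
\end{proof}

\noindent{\it Proof of Theorem \ref{thm:incr}.} By outer continuity we may assume that $L$ is regular. Let $\theta\ge0$ be any smooth convex function vanishing on $K$, for instance $\theta=0$. Let $d_j$ be the mollification of ${\rm dist}(\cdot,K)$ at scale $1/j$, and put
$$\psi_j=d_j+\theta+|x|^2/j-c_j,$$
where $c_j\to0$ is chosen so that $\psi_j<0$ on $K$. The sets $K^j=\{\psi_j\le0\}$ contain $K$ and converge to it. We apply Proposition \ref{prop:master} to $\psi_j$ and $Z\cup K^j$, drop the last term, and let $j\to\infty$. \qed

\medskip
\noindent{\it Proof of Theorem \ref{thm:mono}.} We may assume that $L$ is regular with $0\in{\rm int}\,L$. By Theorem \ref{thm:incr} and \eqref{capconvex},
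$$\Cap_1(\bar\O+sL)-\Cap_1(\bar\O)\ge s\,n(n-1)V(K[n-2],L,\W).$$
Together with \eqref{var1}, this proves \eqref{mono}.

Now let $L=\W$. If $\bar\O=K$, equality holds by \eqref{mv}. If $\bar\O\ne K$, there are disjoint closed balls $B'\supset K$ and $B''\subset\O$. In the proof of Theorem \ref{thm:incr}, choose $\theta$ to vanish on $B'$ and to have positive definite Hessian outside $B'$. Then on $B''$ the gradients $\n\psi_j$ are bounded, and the Hessians $\n^2\psi_j$ are bounded below by a positive multiple of the identity.

For the body $s\W$ we have $\mathcal S=2s\,\sigma_2(\kappa_F)$, where $\kappa_F$ refers to the level sets of $\psi_j$. Since $n\ge3$, it follows that $\mathcal S\ge c_0s$ on $B''$, with $c_0>0$ independent of $j$ and $s$. Keeping this term in Proposition \ref{prop:master}, we improve \eqref{mono} by $c_0|B''|$. So the inequality is strict. \qed

\begin{remark}
In Theorem \ref{thm:mono} it is not enough that $K$ be mean convex. If $H_F>0$ on $\p K$ and $\sigma_2(\kappa_F)<0$ somewhere, then a small outward deformation there decreases $\int H_FF(\nu)\,d\sigma$. Nor can $H_F^+$ be replaced by $H_F$, as one sees by removing many small balls from $\O\setminus K$.
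\end{remark}

\end{document}
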